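# Chaos and uniqueness of equilibrium in a relativistic hard-disk gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a rigorous treatment of the relativistic hard-disk gas that Montakhab, Ghodrat and Barati studied by simulation. For any number of particles, any masses, density, energy and total momentum, and in any dimension $d\ge2$, we prove that the gas is completely hyperbolic. Its phase space therefore consists of at most countably many ergodic components, each of positive measure. We also prove that every stationary ensemble of bounded variation has microcanonical momenta. For equal masses, its one-particle law is the Jüttner distribution up to $O(1/N)$, with the same $\beta$ in the rest frame and in every moving frame. We do not prove that there is only one ergodic component.

## I. Introduction

In 1911 Jüttner [1] proposed that the momenta in a relativistic gas at equilibrium have the density
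$$f_\beta(p)=Z^{-1}e^{-\beta E(p)},\qquad E(p)=\sqrt{m^2+p^2}, \tag{1}$$
in units with $c=1$. Alternatives appeared later [2], and the debate turned to molecular dynamics. Cubero et al. [3] found Eq. (1) in one dimension. Montakhab, Ghodrat and Barati [4] found it for 100 hard disks, at rest and in motion. Later simulations connected the "modified" Jüttner function with sampling in proper time [5]. Equation (1) also follows from the microcanonical ensemble [6], but that derivation assumes the ensemble and does not show that the dynamics selects it.

Much more is known for Newtonian balls. Simányi and Szász proved complete hyperbolicity for typical masses [7], and Simányi proved it for all masses [8] and went on to ergodicity [9]. These theorems concern Euclidean billiards. The relativistic gas is a Minkowski billiard [10], for which Barinov and Ivanov recently proved that collisions cannot accumulate [11]. We know of no earlier proof of hyperbolicity, or of uniqueness of equilibrium, for three or more relativistic balls.

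Here we prove both. The main obstacle is to show that the gas cannot separate into groups that never meet. Newtonian "ball-avoiding" theorems [12] use the uniform motion of each group's center of mass. This fails in our model, because a collision moves energy across a finite distance. We use instead periodic orbits and the convexity of the relativistic energy.

## II. Model

Consider $N\ge2$ balls of diameter $\sigma<L/2$ and masses $m_i>0$ in a periodic box of side $L$ and dimension $d\ge2$. Put $E_i=(m_i^2+p_i^2)^{1/2}$, $v_i=p_i/E_i$ and $H=\sum E_i$. The Hessian $H''$ is positive definite. We abbreviate $a_i-a_j$ to $a_{ij}$.

When balls $i$ and $j$ touch, with $n=q_{ij}/\sigma$, their momenta become
$$p_i'=p_i+\lambda n,\qquad p_j'=p_j-\lambda n,\qquad \lambda=-\frac{2E_iE_j\,n\cdot v_{ij}}{(1-v_c^2)(E_i+E_j)}, \tag{2}$$
where $v_c=n\cdot(p_i+p_j)/(E_i+E_j)$. This is the rule of Ref. [4]. For every unit vector $n$ it defines an analytic involution $R_{ij}(n)$ of the momenta. If $v_{ij}\ne0$, the conservation laws confine $p_j$ to a *collision ellipsoid*, the boosted center-of-mass sphere. The map $R_{ij}(n)$ exchanges the ends of its chords parallel to $n$.

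Fix $\sum p_i=P$ and $H=E>[P^2+(\sum m_i)^2]^{1/2}$, and let $K=d(N-1)$. The momenta then lie on an analytic, strictly convex surface $S$ of dimension $K-1$, on which the velocities are never all equal. Let $\mathcal C$ be the open set of non-overlapping configurations modulo common translations. We assume it is nonempty, but it need not be connected. The phase space is $M=\mathcal C\times S$, with flow $\Phi^t$ and microcanonical probability measure $\mu$.

A collision is *regular* if only one pair touches and $\lambda\neq0$. Regular collisions cannot accumulate, by the following argument of Ref. [11]. Suppose they accumulate at a time $t_*$ and configuration $q_*$. For $t_0$ close to $t_*$, consider $(p(t)-p(t_0))\cdot(q(t)-q_*)$. Its jumps $\lambda(\sigma-n\cdot q_{*ij})$ are nonnegative, and by convexity it strictly increases during flights with $p(t)\ne p(t_0)$. It vanishes at $t_0$ and at $t_*$, so $p$ is constant, a contradiction. Trajectories with an irregular collision form a null set.

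### A. Linearized motion

In free flight, $\delta\dot q=H''\delta p$. At a collision put $\alpha=n\cdot\delta q_{ij}/(n\cdot v_{ij})$ and $z=\delta q-\alpha v$. Then
$$\delta q'=z+\alpha v',\qquad \delta n=z_{ij}/\sigma,\qquad z_{ij}\perp n .$$
Since $v\cdot\delta p=v'\cdot\delta p'$, any two variations satisfy
$$\delta q'\cdot\delta\tilde p'-\delta q\cdot\delta\tilde p=\lambda\, z_{ij}\cdot\tilde z_{ij}/\sigma .$$
The right side is symmetric, so the flow is symplectic and preserves $\mu$. The form $Q=\delta q\cdot\delta p$, familiar from Ref. [13], obeys
$$Q(t)-Q(0)=\int_0^t\delta p\cdot H''\delta p\,ds+\sum_{\rm collisions}\frac{\lambda}{\sigma}|z_{ij}|^2 . \tag{3}$$
This holds for all variations, including those that change $E$ and $P$. The form $Q$ is well defined on $V$, the tangent space of $M$ modulo the flow direction, which has dimension $2K-2$.

A variation $(w,0)$ is *neutral* on a segment if $\delta p$ stays zero. This means that at each collision, for some $\alpha$,
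$$w_{ij}=\alpha v_{ij},\qquad w'=w+\alpha(v'-v). \tag{4}$$
The *trivial* vectors $w_i=a+\alpha v_i$ are always neutral. A segment with no other neutral vectors is *sufficient*. On such a segment the increment (3) is positive definite on $V$.

Equation (4) implies
$$w'\cdot\delta p'=w\cdot\delta p \tag{5}$$
for every variation of $p\in S$ and of $n$. Indeed, $w-\alpha v=w'-\alpha v'$ has equal $i$ and $j$ entries, and $v\cdot\delta p=v'\cdot\delta p'=0$.

### B. Return map

Let $X$ consist of the outgoing collision states and the states where a coordinate of some $q_{iN}$ crosses a multiple of $L$. The return time to $X$ is bounded. Hence the return map $T$ is semialgebraic. It preserves the finite flux measure $\nu$.

Use finitely many semialgebraic charts of bounded slope. Outside a closed semialgebraic set $\mathcal S$ of lower dimension, $T^{\pm1}$, the return time and the one-step displacements of the balls are analytic. The $\epsilon$-neighborhood of $\mathcal S$ has measure $O(\epsilon)$. By the Łojasiewicz inequality, the first two derivatives of these functions are bounded by a negative power of the distance to $\mathcal S$. In particular, the logarithm of that distance is integrable.

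These are the hypotheses of the following results. Let $X_h$ be the set where no Lyapunov exponent of $T$ vanishes.

**(F1)** [14, Parts I and II] For almost every $x\in X_h$, let $W^u(x)$ be the set of points whose past orbits approach that of $x$ exponentially. It is a countable union of smooth disks, on each of which the approach is uniform. A given null set meets $W^u(x)$ in zero leaf volume for almost every $x$.

**(F2)** [14, Part II, Theorem 13.1] Up to a null set, $X_h$ is a union of at most countably many ergodic components of positive measure.

**(F3)** [15, Main Theorem] For each $c>0$, a Hölder continuous map $\pi$ sends a countable Markov shift to nonsingular orbits of $T$ and intertwines the shift with $T$. Almost every point with no exponent in $[-c,c]$ is the image of a sequence in which some symbol recurs infinitely often in the future.

## III. Results

**Theorem 1.** *For all the parameters above, almost every trajectory has $K-1$ positive and $K-1$ negative Lyapunov exponents. The only remaining exponent is that of the flow direction. Up to a null set, $M$ is a union of at most countably many ergodic components, each of positive measure.*

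**Theorem 2.** *Let $f$ be a stationary density with respect to $\mu$ that has bounded variation on $M$. Then $f$ is constant on $\mathcal C_0\times S$ for each connected component $\mathcal C_0$ of $\mathcal C$. In particular, its momentum distribution is microcanonical.*

Bounded variation means that the distributional derivative $Df$ is a finite measure. This allows jumps across hypersurfaces of finite total area.

The *collision graph* of a trajectory joins the pairs that ever collide. By Poincaré recurrence, on almost every trajectory each such pair collides infinitely often in the future.

### A. Connected collision graphs

**Lemma 1.** *Let $G$ be a connected graph on the balls, and let the velocities be pairwise distinct. Suppose $w_{ij}\parallel v_{ij}$ for every edge $ij$. Suppose also that, after any collision of an edge $ij$ with $\lambda\ne0$, the vector (4) satisfies $w'_{jk}\parallel v'_{jk}$ for every adjacent edge $jk$ with $v'_{jk}\neq0$. Then $w$ is trivial.*

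*Proof.* Write $w_{ij}=\alpha_{ij}v_{ij}$. Equation (4) gives
$$w'_{jk}=\alpha_{ij}v'_{jk}+(\alpha_{jk}-\alpha_{ij})v_{jk}.$$
The possible values of $v_j'$ form a homeomorphic image of an ellipsoid, which cannot lie in a line. Choosing $v_j'$ off the line through $v_j$ and $v_k$ gives $\alpha_{jk}=\alpha_{ij}$. Since $G$ is connected, all $\alpha_{ij}$ equal one number $\alpha$, and $w-\alpha v$ is a translation. ∎

**Lemma 2.** *Almost every trajectory with a connected collision graph contains a sufficient segment.*

*Proof.* We adapt Simányi's comparison of true trajectories with freely chosen reflections [8].

*(i) Free normals.* Fix a word $\Sigma$ of $\ell$ pairs. A *history* is a point $\eta=(p^0,n_1,\dots,n_\ell)$ of the connected manifold $S\times(\mathbb S^{d-1})^\ell$. Equation (2) defines the successive momenta $p^1,\dots,p^\ell$, and we put $\Psi(\eta)=(p^0,p^\ell)$.

Call $\eta$ regular if every $\lambda_k\neq0$, which holds off a proper analytic subset. A *chain* is then a sequence $w^0,\dots,w^\ell$ obeying Eq. (4). Any one of its terms determines the others. Let $d+1+\rho(\eta)$ be the dimension of the space of chains.

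We claim that the image of $D\Psi$ is defined by the equations
$$w^\ell\cdot\delta p^\ell=w^0\cdot\delta p^0\quad\text{for all chains}. \tag{6}$$
They hold on the image by Eq. (5). Conversely, suppose some pair $(w^0,w^\ell)$ satisfies this equation on the image. Varying $n_\ell$ alone changes the last colliding pair of momenta by $(y,-y)$, with arbitrary $y\perp v^\ell_{ij}$. Hence $w^\ell_{ij}\parallel v^\ell_{ij}$, and Eq. (4) can be solved for $w^{\ell-1}$. By Eq. (5) we can repeat this step. We obtain a chain whose first term differs from $w^0$ by a trivial vector, which proves the claim. Thus
$$\operatorname{rank}D\Psi=2K-2-\rho. \tag{7}$$
The minimum $\bar\rho(\Sigma)$ of $\rho$ is attained off a proper analytic subset.

*(ii) Long words.* Among the words made of edges of a connected graph $G$, choose one that minimizes $\bar\rho$. Choose a regular history with $\rho=\bar\rho$ and distinct final velocities. By minimality, every chain survives every regular extension by edges of $G$. Lemma 1 then gives $\bar\rho=0$.

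By Eq. (7), $\bar\rho=0$ exactly when the image of $\Psi$ has an interior point. Inserting letters into a word can only enlarge this image, since a collision with $n\perp v_{ij}$ does nothing. If every edge of $G$ recurs infinitely often, every finite word in those edges occurs as a subsequence. So all long enough initial words have $\bar\rho=0$.

*(iii) True trajectories.* Let $U\subset M$ be a connected open set on which the first $\ell$ collisions are regular and spell $\Sigma$. The history $\eta(x)$ is analytic on $U$.

A variation with $\delta p^0=\delta p^\ell=0$ has $Q=0$ at both ends, so it is neutral by Eq. (3). The kernel of $D(\Psi\circ\eta)$ therefore has dimension $\rho+1$. As $\dim M=2K-1$, the map $\Psi\circ\eta$ also has the rank (7).

We show by induction on $\ell$ that $\rho(\eta(x))=\bar\rho(\Sigma)$ almost everywhere on $U$. By analyticity, one such point is enough. The case $\ell=0$ is immediate.

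Let $\Psi^-$ and $\eta^-$ refer to the word without its last letter. By induction, choose $x\in U$ such that $\Psi^-$ has maximal rank at $\eta^-(x)$. It maps a neighborhood $W$ of that history submersively onto a submanifold $\Lambda$. Since $\Psi^-\circ\eta^-$ has the same rank, it maps a neighborhood of $x$ onto an open subset $\Lambda'$ of $\Lambda$.

By Eq. (6), the final vectors of the chains of a history in $W$ are determined by the tangent space of $\Lambda$ at its image. The last collision imposes $w_{ij}\parallel v_{ij}$, a condition that does not involve its normal. So $\rho$ for the full word depends only on the image point in $\Lambda$.

The histories in $W$ with image in $\Lambda'$, extended by an arbitrary last normal, form a nonempty open set. It contains a regular history with $\rho=\bar\rho(\Sigma)$. A point of $U$ with the same image has the same $\rho$, completing the induction.

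Countably many sets $U$ cover the trajectories in question, so (ii) proves the lemma. ∎

**Lemma 3.** *Almost every trajectory containing a sufficient segment has $K-1$ positive and $K-1$ negative exponents.*

*Proof.* This is Wojtkowski's argument [13]. For $k\ge1$ and rational $c\in(0,1)$, consider the points of $X$ where
$$Q(DT^k\xi)-Q(\xi)>c\,|Q(\xi)|\quad\text{for all }\xi\ne0 .$$
Each trajectory in question visits one of these sets, and almost surely does so with positive frequency in both time directions. Since $Q$ never decreases, it grows exponentially on every nonzero vector with $Q\ge0$. Also $|Q|\le C|\xi|^2$. So every nonzero vector in the $(K-1)$-dimensional subspace $\delta p=0$ of $V$ has a positive exponent. Reversing time gives $K-1$ negative exponents. ∎

### B. Absence of isolated groups

**Lemma 4.** *Almost every trajectory has a connected collision graph.*

*Proof.* Suppose that, on a set of positive measure, the graph has fixed components $I_1,\dots,I_s$ with $s\ge2$. Label the balls so that $1\in I_1$ and $2\in I_2$.

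Each group moves as an independent gas with its own conserved $(E_a,P_a)$. These parameters range over a manifold $\Theta$ on which their sums are $(E,P)$. For a single ball, $E_a$ is a function of $P_a$.

The map $S\to\Theta$ is a submersion unless some group of several balls has all its velocities equal. Hence the parameters have an absolutely continuous law. Given them, the state is absolutely continuous with respect to the product of the groups' microcanonical measures, with uniform translations. By Lemmas 2 and 3, each group of several balls is almost surely sufficient and hyperbolic.

*(i) Periodic orbits are almost never resonant.* Consider a sufficient orbit of one group that is periodic up to translation. Let $\tau$ be its period, and let $\Delta\in\mathbb R^d$ be the displacement of the marked ball in one period.

Since $Q$ strictly increases, the monodromy on $V$ has no eigenvalue 1. The orbit therefore continues analytically in $(E_a,P_a)$. Countably many local families contain all such orbits.

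For $\chi\ne0$ and an integer $k$, define
$$\omega(\chi,k)=(\chi\cdot\Delta+k)/\tau .$$
Vary the orbit within its family with $\delta P_a=\chi$ and $\delta E_a=\omega$. Periodicity gives $\delta p(\tau)=\delta p(0)$ and $\delta q_i(\tau)=\delta q_i(0)+\delta\Delta-v_i\,\delta\tau$. Consequently
$$\delta\omega=\frac{\delta P_a\cdot\delta\Delta-\delta E_a\,\delta\tau}{\tau}=\frac{Q(\tau)-Q(0)}{\tau}>0, \tag{8}$$
where the inequality follows from Eq. (3) and $\delta P_a\neq0$.

We regard a single ball as its own periodic orbit, with $\omega=\chi\cdot v$. Then $\delta P_a=\chi$ again gives $\delta E_a=\omega$ and $\delta\omega=\chi\cdot H''\chi>0$.

A *resonance* between orbits of $I_1$ and $I_2$ is a relation
$$\omega_1(\chi,k_1)+\omega_2(-\chi,k_2)=0,\qquad 0\ne\chi\in L^{-1}\mathbb Z^d. \tag{9}$$
Where it holds, the variation $\delta P_1=-\delta P_2=\chi$, $\delta E_a=\omega_a$ is tangent to $\Theta$. By Eq. (8) it strictly increases the left side of Eq. (9). Each resonance therefore confines the parameters to a hypersurface. We fix parameters outside these countably many hypersurfaces at which the separation still has positive conditional measure.

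For any two such periodic orbits, the two phases and the relative translation perform a linear flow on a torus. Since Eq. (9) never holds, Kronecker's theorem shows that every orbit closure is invariant under all relative translations. By compactness there is a time $t_0$, depending on the two orbits, such that
$$\min_{0\le t\le t_0}|q_{12}(t)|<\sigma/4 \tag{10}$$
for all initial phases and translations.

*(ii) Unstable manifolds reach periodic orbits.* Let $x$ be a typical sufficient section point of one group. By (F3), $x=\pi(b)$ for a sequence $b$ in which some symbol recurs. Choose $j<k$ with $b_j=b_k$. Keep $b$ before position $k$, and from there on repeat the block $b_j\dots b_{k-1}$ forever.

By Hölder continuity, the new sequence codes a point $y^*\in W^u(x)$. Its nonsingular future converges to the periodic orbit coded by the block. This is a symbolic form of Katok's closing argument [16].

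Since $x$ is recurrent, long blocks give periodic orbits passing arbitrarily close to $x$. Sufficiency is an open condition, so we can take the periodic orbit sufficient.

*(iii) The groups must meet.* We use a version of Hopf's argument. Let $I_1$ and $I_2$ move independently. Call their joint state *avoiding* if $\liminf_{t\to-\infty}|q_{12}|>\sigma/2$. By recurrence, almost every avoiding state has $|q_{12}|\ge\sigma/2$ at all times.

A joint state is specified by two section points $y_1,y_2$, together with a time shift and a translation for each group. For a single ball the section is one point. By Fubini's theorem, for $(y_1,y_2)$ outside a null set $\mathcal N$, the preceding implication holds for almost all shifts and translations.

By assumption there is a state with $|q_{12}|\ge\sigma$ at all times whose section points $x_1,x_2$ are typical. We may require that (ii) applies to both. Applying (F1) in each factor, we may also require that $\mathcal N$ has zero volume in $W^u(x_1)\times W^u(x_2)$.

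Let $y_a\in W^u(x_a)$. The past orbit of $x_a$ approaches $\mathcal S$ at most subexponentially. So the past return times and displacements of $y_a$ differ from those of $x_a$ by exponentially small amounts. Summing these differences gives a time shift and a translation, locally bounded in $y_a$, that make the two motions asymptotic as $t\to-\infty$.

The resulting joint state is avoiding. It remains so under further shifts and translations smaller than $\sigma/10$, because all speeds are below 1. Thus, for $(y_1,y_2)\notin\mathcal N$, one of these states has $|q_{12}|\ge\sigma/2$ at all times.

Now choose $(y_1,y_2)\notin\mathcal N$ very close, within the leaves, to $(y_1^*,y_2^*)$. The two groups then follow their periodic orbits closely and simultaneously for a time $t_0$. Equation (10) gives $|q_{12}|<\sigma/2$ at some time, a contradiction. ∎

Lemmas 2–4 and (F2) prove Theorem 1.

### C. Uniqueness of equilibrium

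We now prove Theorem 2. Monotonicity of $Q$ on normals to hypersurfaces is an idea from Refs. [9,13]. We apply it to the whole measure $Df$.

Two standard facts are needed [17, Lemma 3.76 and Theorem 3.77]. The measure $Df$ vanishes on sets of zero codimension-one Hausdorff measure. Its restriction to a smooth hypersurface is normal to that hypersurface.

Write $Df=(g_q,g_p)|Df|$. Stationarity implies that this covector annihilates the flow direction. It therefore defines a vector $\xi=(\delta q,\delta p)=(g_p,-g_q)$ in $V$. Regular segments of the flow are symplectic and preserve $f$, so they carry the vector measure $\xi|Df|$ to itself. Define the finite measure
$$\kappa=\max\{Q(\xi),0\}^{1/2}\,|Df| .$$

*(i) Singularities carry no $\kappa$-mass.* Let $O\subset M$ be the open set of points whose trajectories are regular on $[0,1]$ and are not at a collision at time 1. Since collisions cannot accumulate, a point can fail to lie in $O$ in only two ways.

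It may be at a regular collision at time 1. Such points form countably many hypersurfaces transverse to the flow. They carry no $|Df|$-mass, because $Df$ annihilates the flow direction.

Otherwise, it reaches a grazing or multiple contact after finitely many regular collisions. These contact states form finitely many manifolds of dimension at most $2K-3$. At each such state, a nonzero covector $(\zeta,0)$ annihilates both the manifold and the flow direction. For grazing, $\zeta$ is the contact normal. For a multiple contact, it is a combination of two contact normals that annihilates $v$. The corresponding vector has $Q=0$.

Flow these manifolds backward. By the area formula, we obtain countably many hypersurfaces and a set of zero codimension-one measure. The normals to the hypersurfaces are the transported covectors $(\zeta,0)$, which have $Q\le0$ by Eq. (3). Hence $\kappa(M\setminus O)=0$.

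*(ii) The density does not depend on position.* By Eq. (3),
$$\kappa(M)\ \ge\ \kappa(\Phi^1O)=\int_O\max\{Q(D\Phi^1\xi),0\}^{1/2}\,d|Df|\ \ge\ \kappa(O)=\kappa(M).$$
Thus $Q$ is constant during $[0,1]$ at $\kappa$-almost every point. This forces $\delta p=0$ and so $Q=0$. But $Q>0$ at $\kappa$-almost every point, so $\kappa=0$.

Reversing time likewise excludes $Q<0$. Hence $Q(\xi)=0$ almost everywhere for $|Df|$. Invariance under short free flights and Eq. (3) now give $\delta p=0$, that is, $g_q=0$. Therefore $f=F(p)$ on $\mathcal C_0\times S$.

*(iii) The density does not depend on momentum.* Let $G$ join the pairs that have regular collisions on the boundary of $\mathcal C_0$. It is connected by Lemma 4. For each edge, stationarity gives $F\circ R_{ij}(n)=F$ for almost every $n$ in an open set.

An affine change of variables turns a collision ellipsoid into a sphere, and these maps into reflections. Almost all the reflections in an open set generate a dense subgroup of $O(d)$. Hence $F$ is almost everywhere constant on almost every collision ellipsoid of each edge.

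It follows that $F$ is invariant under all $R_{ij}(n)$ with $ij\in G$. It is annihilated by the vector fields tangent to those ellipsoids, and by their images under these maps.

Take a point of $S$ with distinct velocities, and a covector $w$ that annihilates all these fields there. By Eq. (5), $w$ satisfies the hypotheses of Lemma 1. So it is trivial and vanishes on the tangent space of $S$. The fields therefore span that space, and $DF=0$ near the point.

The sets $v_i=v_j$ are empty or have codimension at least two in $S$. Their complement is connected, so $F$ is constant. ∎

### D. Rest frame

Take equal masses, $P=0$ and $E=N\varepsilon$, as in Ref. [4]. Choose $\beta$ so that $f_\beta$ has mean energy $\varepsilon$. Below, $N$ is large enough and $C$ depends only on $d$, $m$ and $\varepsilon$.

**Corollary.** *Every stationary ensemble of bounded variation has a one-particle momentum density $f_N$ with*
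$$|f_N(p)-f_\beta(p)|\le \frac CN(1+p^2)f_\beta(p). \tag{11}$$
*Almost every trajectory belongs to an ergodic component $A$ with $\mu(A)>0$. For $|\varphi|\le1$, the time average $\bar\varphi$ of $N^{-1}\sum\varphi(p_i)$ satisfies*
$$\Big|\bar\varphi-\int\varphi f_\beta\Big|\le2\sqrt{\frac{\ln[C/\mu(A)]}{N}} . \tag{12}$$

*Proof.* The dynamical input is Theorems 1 and 2. The rest is Khinchin's method [18].

Microcanonical momenta are independent Jüttner momenta conditioned on their total energy and momentum. Let $g_k$ be the density of the sum of $k$ independent vectors $(E(p),p)$, and put $\bar y=(\varepsilon,0)$.

The invariant two-body phase volume is proportional to $p_*^{d-2}/M_*$, where $p_*$ is the center-of-mass momentum and $M_*\ge2m$ is the invariant mass. Hence $g_2$ is bounded. The local Edgeworth expansion [19, Theorem 19.2] gives, uniformly in $y$,
$$k^{(d+1)/2}g_k(k\bar y+y)=\mathcal G(y/\sqrt k)\big[1+k^{-1/2}\mathcal P(y/\sqrt k)\big]+O(1/k),$$
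with $\mathcal G$ a Gaussian and $\mathcal P$ an odd polynomial. Equation (11) follows from
$$f_N(p)=f_\beta(p)\,\frac{g_{N-1}\big(N\bar y-(E(p),p)\big)}{g_N(N\bar y)} .$$

The same expansion bounds the joint density of any $\lceil N/2\rceil$ momenta by $C$ times the Jüttner product. Let $Y=N^{-1}\sum\varphi(p_i)-\int\varphi f_\beta$. Split the sum into two halves and apply the Cauchy–Schwarz and Hoeffding inequalities. This gives $\int e^{sY}d\mu\le Ce^{s^2/N}$ for real $s$.

By the ergodic theorem, the time average $\bar Y$ is the average of $Y$ over $A$. Jensen's inequality gives $e^{s\bar Y}\le Ce^{s^2/N}/\mu(A)$. Optimizing over $s$ proves Eq. (12). ∎

### E. Moving frame

Suppose an observer sees the gas move with velocity $u$ along $x$, and put $\gamma=(1-u^2)^{-1/2}$. In this subsection primes refer to that observer, who samples the world lines at equal $t'$.

Along a world line $dt'=\gamma(1+uv_x)dt$. Averages over space and time in the two frames are therefore related by
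$$\langle\varphi\rangle'=\frac{\langle(1+uv_x)\varphi(p')\rangle}{\langle1+uv_x\rangle}. \tag{13}$$
This relation is kinematic [20] and needs no covariance of the collision rule. We have $d^dp'=\gamma(1+uv_x)d^dp$ and $E=\gamma(E'-up'_x)$. So Eq. (13) turns $f_\beta$ into
$$f'_\beta(p')=\frac{1}{\gamma Z}\,e^{-\beta\gamma(E'-up'_x)} . \tag{14}$$
For $|\varphi|\le1$, the errors implied by Eqs. (11) and (12) grow by at most a factor $3/(1-|u|)$. The equality of $\beta$ in the two frames, obtained in Ref. [4] by fitting, thus holds for every $u$.

## IV. Statistical thermometer

Integration by parts in Eq. (14) gives $\langle p'_yv'_y\rangle'=1/(\beta\gamma)$. By Eqs. (11) and (13), this reading holds up to $O(1/N)$ in every stationary ensemble of bounded variation, at any density. No choice among such ensembles can change it. Whether one calls $1/\beta$ or $1/(\beta\gamma)$ the moving temperature remains a convention, as argued in Ref. [4].

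## V. Concluding remarks

We have proved that the relativistic hard-ball gas is completely hyperbolic for all parameters. Within the class of bounded variation, its equilibrium momentum distribution is unique. For equal masses and large $N$, that distribution approaches Jüttner's in every frame.

Full ergodicity is not proved here, and we have no lower bound on $\mu(A)$ in Eq. (12). The usual local ergodic theorem assumes a non-contraction property [13]. Newtonian collisions supply it because the map (4) is then an isometry, and we have no substitute for this in the relativistic case. Theorem 2 does restrict how ergodicity could fail: any invariant set that divides some $\mathcal C_0\times S$ into two parts of positive measure must have infinite perimeter.
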